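\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}

\title{A Quasipolynomial Bound for Moser's Cube Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
How dense can a subset of $\{-1,0,1\}^n$ be if no three of its points are collinear? This question was raised by Moser in 1970. We prove that the density is $O(e^{-c\sqrt{\log n}})$. The previous upper bound was $O((\log\log\log\log n)^{-c})$, and the best known constructions have density of order $n^{-1/2}$.
\end{abstract}

\section{Introduction}

A set $\M\subseteq\{-1,0,1\}^n$ is called a \emph{Moser set} if no three of its points are collinear, or equivalently if it does not contain $z-u,z,z+u$ with $u\neq0$. Moser \cite{moser} asked how large such a set can be. (For the history of the problem, and for small $n$, see \cite{polymoser}.)

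The points with a given number of non-zero coordinates lie on a sphere, and so form a Moser set. The largest of these sets has size of order $3^n/\sqrt n$. Lower bounds of this order go back to Koml\'os \cite{komlos} and Chv\'atal \cite{chvatal}, and only the constant has been improved since \cite{polymoser}.

The upper bounds have been far weaker. That Moser sets have density $o(1)$ follows from the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{fk}. Polymath's proof of that theorem \cite{polydhj} gives density $O((\log^*n)^{-1/2})$. The best bound we know of is $O((\log\log\log\log n)^{-c})$, which comes from the work of Bhangale, Khot, Liu and Minzer \cite{bklm} on combinatorial lines.

Here we show that the density is $O(e^{-c\sqrt{\log n}})$. So the dimension at which density $\delta$ forces a line is at most $\exp(O(\log^2(2/\delta)))$. This is quasipolynomial in $1/\delta$, where the earlier bound was quadruply exponential and the lower bound is of order $\delta^{-2}$. We do not determine the exact order of magnitude, which remains open.

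We use Katona-type averaging \cite{katona}, as Leader and Long \cite{ll} did for tilted Sperner families. From a random ordering they build a chain whose steps alter several coordinates at once, in a manner suited to the problem, while each member stays uniformly distributed in its level. We average twice. An ordinary random chain finds many points of $\M$ above which $\M$ is still dense. The absence of lines centred at these points turns out to be explained by a few linear phases. We then tilt the chain, replacing its steps by signed blocks of coordinates that hardly move these phases, and show that this can be done without noticeably changing the distribution of a random member. The density on suitable supports doubles, and the dimension falls by a factor that is only polynomial in $1/\delta$ and $\log n$.

Some further ideas are borrowed. Running a density increment in the measure given by a random chain follows \cite{polydhj}. Using many phases at once to gain a constant factor is due to Heath-Brown \cite{hb} and Szemer\'edi \cite{sz}. Looking for product functions after a random restriction, and merging coordinates to make them constant, are ideas from \cite{bkm,csp,bklm}; we need versions with polynomial losses, and prove them below. The one substantial result that we quote is the analysis of the product test by Harrow and Montanaro \cite{hm}.

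\section{Forbidding a line}

Write $Q_V=\{-1,0,1\}^V$ and $Q_n=Q_{[n]}$. The \emph{support} of a point $z$ is its set of non-zero coordinates, and $Z(z)$ denotes its set of zero coordinates. Take a random ordering of $[n]$ and a random sign for each coordinate, and let $C_k$ have these signs on the first $k$ coordinates of the ordering and zeros elsewhere. We call $C_0,\ldots,C_n$ the \emph{random chain}, and write $\mu$ for the law of a uniformly chosen member of it. Thus
\[
\mu(\M)=\frac1{n+1}\sum_{k=0}^n\frac{|\M_k|}{2^k\binom nk},
\]
where $\M_k$ consists of the points of $\M$ with support of size $k$. We use the same letter $\mu$ on every cube $Q_V$.

Let $\mu_p$ be the product measure in which a coordinate equals each of $\pm1$ with probability $p/2$. The beta integral gives $\mu=\int_0^1\mu_p\,dp$. In particular, the average of $\mu_p$ over a subinterval of $[0,1]$ of length $1-\sigma$ is within $\sigma$ of $\mu$. Here and below, distances between laws are in total variation.

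\begin{thm}\label{main}
There are absolute constants $C,c>0$ such that every Moser set $\M\subseteq Q_n$ satisfies
\[
\mu(\M)\le Ce^{-c\sqrt{\log n}}\qquad\text{and}\qquad|\M|\le C3^ne^{-c\sqrt{\log n}}.
\]
\end{thm}

A \emph{subspace} of dimension $m$ is a set $\{z+\sum_jy_jt_j:y\in Q_m\}$, where $z,t_1,\ldots,t_m\in Q_n$ have disjoint supports and each $t_j\ne0$. We call $z$ its \emph{base point}, and identify the subspace with $Q_m$. A Moser set meets any subspace in a Moser set. If $f$ is the indicator function of $\M$, we define the \emph{excess} of $\M$ over $\alpha$ by
\[
e_\alpha(\M)=\max_g\ \E_\mu(f-\alpha)g,
\]
where $g$ ranges over the $\{0,1\}$-valued functions that depend only on the support. Theorem \ref{main} will come from iterating the next statement.

\begin{lem}\label{increment}
There is an absolute constant $C_0$ with the following property. Let $n\ge3$, $0<\alpha\le1$ and $0<\gamma\le1/2$, and suppose that $m=n(\gamma/\log n)^{C_0}\ge1$. If $\M\subseteq Q_n$ is a Moser set with $e_\alpha(\M)\ge\gamma$, then the trace $\M'$ of $\M$ on some subspace of dimension at least $m$ has $e_{2\alpha}(\M')\ge\gamma/4$.
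\end{lem}

We begin by finding many suitable centres. The device of cutting a chain at its first visit to a family is familiar from forbidden subposet problems (see \cite{gl}). For a function $\varphi$ on $Q_n$, put $\bar\varphi(z)=\E\,\varphi(z+u)$, where $u$ has law $\mu$ on $Q_{Z(z)}$.

\begin{lem}\label{chain}
Let $\M\subseteq Q_n$, and suppose that $\varphi\le1_\M$ and $\E_\mu\varphi\ge\gamma>0$. Then the set
\[
\G=\{z\in\M:(|Z(z)|+1)\bar\varphi(z)\ge\gamma(n+1)/2\}
\]
has $\mu(\G)\ge\gamma/2$. Each $z\in\G$ has $\bar\varphi(z)\ge\gamma/2$ and $|Z(z)|+1\ge\gamma n/2$.
\end{lem}

\begin{proof}
The expected sum of $\varphi$ along the random chain is at least $\gamma(n+1)$. Cut the chain just before its first member in $\M\setminus\G$, if there is one. Before the cut we have $\varphi\le1_\G$, so this part contributes at most $(n+1)\mu(\G)$. Given that the second part starts at $z$, it is a random chain in $z+Q_{Z(z)}$, so its expected sum is $(|Z(z)|+1)\bar\varphi(z)<\gamma(n+1)/2$. Hence $\gamma\le\mu(\G)+\gamma/2$. The last assertion holds because $|Z(z)|\le n$ and $\bar\varphi\le1$.
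\end{proof}

\section{Finding linear phases}

In this section we show that, in a weak sense, any bounded function depends on the signs in a small random set of coordinates only through a few linear phases. We first record that such a set of coordinates has little effect on an average.

\begin{lem}\label{hide}
Let $h:Q_V\to[0,1]$.

(i) Let $x\in Q_V$ and $A\subseteq V$ be random, with the pairs $(x_i,1_{i\in A})$ independent. If always $\PP(i\in A\mid x_i)\le\kappa\le1/2$, then $\E(h(x)\mid A,x_A)$ has variance at most $2\kappa$.

(ii) Let $A$ contain each element of $V$ independently with probability $\epsilon$, and let $a\in Q_A$ have law $\mu_{p'}$, for any $p'\in[0,1]$. If $u$ has law $\mu$ on $Q_{V\setminus A}$, then
\[
\E_{A,a}\big|\E_uh(a,u)-\E_\mu h\big|\le5\epsilon^{1/3}.
\]
\end{lem}

\begin{proof}
(i) If $\chi(x_i)$ has mean zero, then its conditional expectation has second moment
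\[
\E\chi^21_{i\in A}+\frac{(\E\chi1_{i\in A})^2}{\PP(i\notin A)}\le\frac{\E\chi^21_{i\in A}}{\PP(i\notin A)}\le2\kappa\,\E\chi^2 .
\]
Take the orthogonal decomposition $h=\sum_Sh_S$, where $h_S$ depends only on $x_S$ and has mean zero in each of these coordinates. Conditioning acts on each coordinate separately. So it keeps the $h_S$ orthogonal and multiplies $\E h_S^2$ by at most $(2\kappa)^{|S|}$, which gives (i).

(ii) Put $\lambda=\epsilon^{1/3}$, and assume as we may that $\lambda<1/5$. If $u$ has law $\mu_p$, then $(a,u)$ has law $\mu_{p''}$, where $p''=\epsilon p'+(1-\epsilon)p$. For $p\in[\lambda,1-\lambda]$ we can apply (i) with $\kappa=2\lambda^2$, so the expected deviation from $\E_{\mu_{p''}}h$ is at most $2\lambda$. The other values of $p$ have measure $2\lambda$, and the average of $\mu_{p''}$ over $p\in[0,1]$ is within $\epsilon$ of $\mu$.
\end{proof}

The result that we need from \cite[Theorem 1]{hm} is as follows. Let $T,T',R$ be independent uniform subsets of a finite set $A$, and put
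\begin{equation}\label{swap}
S=(T\cap R)\cup(T'\setminus R),\qquad S'=(T'\cap R)\cup(T\setminus R).
\end{equation}
Suppose that $\xi:\mathcal P(A)\to\mathbb C$ has $\E|\xi|^2=1$ and $\E\,\xi(T)\xi(T')\overline{\xi(S)\xi(S')}\ge1-\beta$. (This average is real: it is the acceptance probability of the product test.) Then there is a function $\pi(T)=\prod_{i\in A}\pi_i(1_{i\in T})$ with $\E|\xi-\pi|^2=O(\beta)$, the implied constant being absolute.

We extend this to matrices. Write $\|\cdot\|$ for the Hilbert--Schmidt norm, $\|\cdot\|_\op$ for the operator norm, and $[G,H]=GH-HG$. Let $(T_1,T_2)$ be a random pair of disjoint subsets of $A$, each element independently going into $T_1$ with probability $1/4$ and into $T_2$ with probability $1/4$.

\begin{lem}\label{matrix}
Let $X(T)$, $T\subseteq A$, be unitary $r\times r$ matrices, and let $\beta>0$ satisfy
\[
\E\|X(T_1\cup T_2)-X(T_1)X(T_2)\|\le\beta.
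\]
Then in some orthonormal basis there are diagonal matrices $X'(T)$, with entries $c_l\prod_{i\in T}\omega_{l,i}$ where $|c_l|=|\omega_{l,i}|=1$, such that $\E\|X(T)-X'(T)\|\le Cr^C\beta^c$ for uniform $T$. Here $C$ and $0<c\le1$ are absolute constants.
\end{lem}

\begin{proof}
We may assume $\beta\le1$. Write $\approx$ when the expected norm of the difference has a bound of the stated form. If $T,T'$ are independent and uniform, then any two of $T\cap T'$, $T\setminus T'$, $T'\setminus T$ are distributed as $(T_1,T_2)$. Since $X(T_1)X(T_2)$ and $X(T_2)X(T_1)$ are both close to $X(T_1\cup T_2)$, it follows that $\E\|[X(T),X(T')]\|=O(\beta)$.

We first find the basis. Let $H_1,H_2,\ldots$ be independent copies of the Hermitian matrix $\zeta X(T)+\bar\zeta X(T)^*$, with $\zeta$ uniform in $\{\pm1,\pm\mathrm i\}$, and let $G_k=H_1+\cdots+H_k$. Define $\psi(G)=\max_J\tr(GJ)$, over Hermitian $J$ with eigenvalues $1,\ldots,r$. Put $L=\lceil\beta^{-2/3}\rceil$. As the $H_k$ have mean zero, $\E\psi(G_L)\le r^{3/2}\E\|G_L\|\le2r^2\sqrt L$. So for some $0\le k<L$, the matrices $G=G_k$ and $H=H_{k+1}$ satisfy
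\begin{equation}\label{plateau}
\E\psi(G+H)-\E\psi(G)\le2r^2/\sqrt L .
\end{equation}

Let $J=J(G)$ attain $\psi(G)$. Differentiating under unitary conjugation shows that $[G,J]=0$. Let $Y=[H,J]/(8r)$, which is skew-Hermitian, and put $J'=e^YJe^{-Y}$. Since $\|H\|_\op\le2$ and $\|J\|_\op=r$, Taylor's theorem gives
\[
\tr(HJ')\ge\tr(HJ)+\tr(H[Y,J])-4r\|Y\|^2=\tr(HJ)+\frac{\|[H,J]\|^2}{16r}.
\]
Also $[G,Y]=[[G,H],J]/(8r)$, so
\[
\tr(GJ')\ge\psi(G)-\|J\|\,\|[G,Y]\|\ge\psi(G)-r^2\|[G,H]\|.
\]
Now $\psi(G+H)\ge\tr((G+H)J')$, while $\E\tr(HJ)=0$ and $\E\|[G,H]\|=O(L\beta)$. Comparing with (\ref{plateau}), we get $\E\|[H,J]\|^2=O(r^3\beta^{1/3})$. Fix a value of $G$ for which this bound holds, and use the eigenbasis of $J$. The eigenvalues differ by at least $1$, so the off-diagonal part of $H$ is $\approx0$. Taking $\zeta=1$ and $\zeta=\mathrm i$ gives the same for $X(T)$. Thus $X(T)\approx\operatorname{diag}(\xi_l(T))$ for some functions $\xi_l$ of modulus $1$.

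With $S,S'$ as in (\ref{swap}), splitting each set along $R$ gives
\[
X(T)X(S)^*\approx X(T\setminus R)X(T'\setminus R)^*\approx X(S')X(T')^*.
\]
The four sets $T,S,S',T'$ are each uniform, so $\xi_l(T)\xi_l(T')\overline{\xi_l(S)\xi_l(S')}\approx1$. By the result of Harrow and Montanaro, $\xi_l\approx\pi$ for a product function $\pi$. Write $\pi=|\pi|\pi'$, where $\pi'$ is a product function whose factors have modulus $1$. Then $|\pi-\pi'|=\big||\pi|-1\big|\le|\pi-\xi_l|$, and so $\xi_l\approx\pi'$.
\end{proof}

Now let $f:Q_V\to[0,1]$. Split $V$ at random into parts $A,B,U$, each element independently going into $A$ with probability $\epsilon$ and into $B$ with probability $\kappa$. For $a\in Q_A$, define an operator $M_a:L^2(Q_U,\mu)\to L^2(\{\pm1\}^B)$ by
\[
(M_aw)(b)=\E_uf(a,b,u)w(u).
\]
The spaces are complex, and $\{\pm1\}^B$ has the uniform probability measure, so $\|M_a\|\le1$.

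\begin{lem}\label{phases}
There is an absolute constant $C_1\ge2$ with the following property. Suppose that $0<\eta\le\kappa\le1/2$ and $0<\epsilon\le\eta^{C_1}$. Then for each split we can choose at most $\eta^{-2}$ vectors $\theta_l\in\mathbb R^A$ so that
\[
\E\|M_a-M_{a'}\|_\op\le5\eta
\]
whenever $a,a'$ are random points that each have law $\mu$ given the split, have the same support, and have every $\theta_l\cdot(a-a')$ within $\eta$ of $2\pi\mathbb Z$. The expectation includes the choice of split.
\end{lem}

\begin{proof}
In this proof $\approx$ means that the expected Hilbert--Schmidt norm of the difference is at most $\eta^{-C}\epsilon^c$, for some absolute $C,c>0$. All the operators below have operator norm at most $\eta^{-O(1)}$, so such relations may be multiplied together.

We start with two relations. For $s\in Q_{V\setminus B}$, let $\Phi(s)$ be the operator on $L^2(\{\pm1\}^B)$ with kernel
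\[
(b,b')\mapsto\E_wf(w+s,b)f(w-s,b'),
\]
where $w$ has law $\mu$ on the zero coordinates of $s$ in $V\setminus B$. It depends only on $B$ and $s$. Call a random pair $(a,a')$ in $Q_A$ \emph{admissible} if its law is a mixture of laws under which the pairs $(a_i,a_i')$ are independent and identically distributed, are symmetric under negation, and have $|a_i|=|a_i'|$. (The mixture may not depend on the split.) For such a pair,
\begin{equation}\label{left}
M_aM_{a'}^*\approx\Phi\big((a-a')/2\big),
\end{equation}
where $(a-a')/2$ is extended by zero on $U$. Indeed, condition on the component of the mixture, on $B$ and on $s=(a-a')/2$. Each remaining coordinate lies in $A$ independently with probability at most $2\epsilon$, and on these coordinates $a=a'$ has some law $\mu_{p'}$. So Lemma \ref{hide}(ii) applies to each entry of the kernel. In particular $M_aM_a^*\approx\Gamma$, where $\Gamma=\Phi(0)$ is positive semidefinite with trace at most $1$.

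Secondly, if $a$ and $a'$ are each uniform in $\{\pm1\}^A$, then
\begin{equation}\label{right}
M_a^*M_a\approx M_{a'}^*M_{a'}.
\end{equation}
To see this, condition on $U$ and apply Lemma \ref{hide}(i) to each entry $\E_bf(a,b,u)f(a,b,u')$ of the kernel. A coordinate outside $U$ lies in $A$ with probability at most $\epsilon/\eta$, independently of its sign.

At most $\eta^{-2}$ eigenvalues of $\Gamma$ are as large as $\eta^2$. So $[\eta^2,2\eta^2]$ contains an open interval of length $\eta^4/2$ that is free of eigenvalues. Let $P$ be the spectral projection for the eigenvalues above this interval. Identify its range with $\mathbb C^r$, where $r\le\eta^{-2}$, and put $N_a=\Gamma^{-1/2}PM_a$. Whenever $M_aM_a^*\approx\Gamma$ we have
\begin{equation}\label{tail}
N_aN_a^*\approx I\qquad\text{and}\qquad\E\|(1-P)M_a\|_\op\le\sqrt2\,\eta+\eta^{-C}\epsilon^c .
\end{equation}

Let $(a,a')$ be an admissible pair in $\{\pm1\}^A$, and put $K=M_aM_{a'}^*$. By (\ref{left}) and (\ref{right}),
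\[
\Gamma K\approx M_aM_a^*M_aM_{a'}^*\approx M_aM_{a'}^*M_{a'}M_{a'}^*\approx K\Gamma,
\]
and similarly $KK^*\approx\Gamma^2$. The operator $\Gamma^{-1}P$ is a function of $\Gamma$ that has Lipschitz constant at most $2\eta^{-6}$ on the spectrum. Comparing entries in an eigenbasis gives $\|[\Gamma^{-1}P,K]\|\le2\eta^{-6}\|[\Gamma,K]\|$. Hence $K\Gamma^{-1}PK^*\approx\Gamma P$, which implies that $W=N_aN_{a'}^*$ satisfies $WW^*\approx I$. Expanding $\|N_a-WN_{a'}\|^2$ as a trace, we obtain
\begin{equation}\label{transport}
N_a\approx(N_aN_{a'}^*)N_{a'}.
\end{equation}

Let $a$ be uniform in $\{\pm1\}^A$, and let $a^T$ be obtained from it by changing the signs on $T$. Let $X(T)$ be a unitary matrix nearest to $N_{a^T}N_a^*$. As $WW^*\approx I$, we have $X(T)\approx N_{a^T}N_a^*$ when $T$ is $T_1$, $T_2$ or $T_1\cup T_2$. The admissible pairs $(a^{T_1\cup T_2},a^{T_2})$ and $(a^{T_1},a)$ have the same difference, so (\ref{left}) and (\ref{transport}) give
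\[
N_{a^{T_1\cup T_2}}\approx X(T_1)N_{a^{T_2}}\approx X(T_1)X(T_2)N_a .
\]
Multiplying by $N_a^*$, we find that $X(T_1\cup T_2)\approx X(T_1)X(T_2)$. Apply Lemma \ref{matrix} for each split and each $a$, and average using Jensen's inequality. This gives $N_{a^T}\approx X'(T)N_a$ for uniform $T$. For each split, fix the value of $a$ with the smallest error. Each diagonal entry of $X'(T)$ is then a constant multiple of $e^{\mathrm i\theta_l\cdot a^T}$ for some $\theta_l\in\mathbb R^A$. These are our vectors. Writing $D(a)=\operatorname{diag}(e^{\mathrm i\theta_l\cdot a})$ and renaming $a^T$ as $a$, we have
\begin{equation}\label{top}
N_a\approx D(a)N\quad\text{for uniform }a\in\{\pm1\}^A,
\end{equation}
where $N$ depends only on the split. By (\ref{tail}), $NN^*\approx I$.

It remains to allow zeros. Let $a$ have law $\mu$, and let $a'$ have the same support and independent signs. Form $\tilde a$ and $\tilde a'$ by filling in their zeros with the same random signs. The two pairs are admissible and have the same difference, so (\ref{left}) and (\ref{top}) give
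\[
N_aN_{a'}^*\approx N_{\tilde a}N_{\tilde a'}^*\approx D(a)D(a')^*.
\]
Together with (\ref{tail}), this yields $D(a)^*N_a\approx D(a')^*N_{a'}$. Thus $D(a)^*N_a$ is $\approx$ its average over all points with the same support.

For any pair $(a,a')$ as in the statement, we therefore have $N_{a'}\approx D(a'-a)N_a$, and $\|D(a'-a)-I\|_\op\le\eta$. Since $PM_a=\Gamma^{1/2}N_a$, it follows from (\ref{tail}) that
\[
\E\|M_a-M_{a'}\|_\op\le(1+2\sqrt2)\eta+\eta^{-C}\epsilon^c.
\]
This is at most $5\eta$ if $C_1$ is large enough.
\end{proof}

\section{Tilting the chain}

A random chain in a subspace moves by the blocks $\pm t_j$ rather than by single coordinates. We now choose these blocks so that given phases are almost constant, while a random member of the chain still has almost the law $\mu$. It matters here that the blocks use up nearly all of a random set of coordinates, so we find them in several rounds.

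\begin{lem}\label{tilt}
There is an absolute constant $C_2$ with the following property. Let $N\ge3$, $r\ge1$, $0<\eta\le1/2$ and $\theta_1,\ldots,\theta_r\in\mathbb R^N$, and suppose that $m=N(\eta/(r\log N))^{C_2}\ge1$. Then there is a random subspace $\Sigma$ of $Q_N$, of dimension at least $m$, such that

(i) if $z$ is the base point and $x\in\Sigma$, then every $\theta_l\cdot(x-z)$ is within $1/N$ of $2\pi\mathbb Z$;

(ii) if we choose $\Sigma$, and then a point according to the measure $\mu$ of $\Sigma$, the law of this point is within $\eta$ of the measure $\mu$ of $Q_N$.
\end{lem}

\begin{proof}
Call a non-zero $t\in Q_N$ \emph{neutral} if every $\theta_l\cdot t$ is within $N^{-2}$ of $2\pi\mathbb Z$. Put
\[
s=\lceil r\log_2(7N^2)\rceil+1,\quad L=\lfloor\log_2N\rfloor+1,\quad\lambda=\frac\eta8,\quad\rho=\frac{\lambda^4}{500s^2L^2}.
\]
Any $s$ coordinates contain the support of a neutral vector: by the pigeonhole principle, two of the $2^s$ zero-one vectors on them have neutral difference.

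Let $R$ contain each coordinate independently with probability $\rho$, and take $R$ as the first \emph{pool}. If the current pool has at least $2s$ elements, divide it uniformly at random into groups of sizes between $2s$ and $4s$, these sizes depending only on the size of the pool. From each group, remove disjoint supports of neutral vectors until fewer than $s$ coordinates are left. The coordinates left over form the next pool, which is less than half as large. Stop when the pool has fewer than $2s$ elements.

Let $t_1,t_2,\ldots$ be the neutral vectors found. On all other coordinates choose $z$ with law $\mu_p$, where $p$ is uniform in $[0,1]$. This defines a subspace satisfying (i). A random point of it is $x=z+\sum y_jt_j$, where $y$ has law $\mu_{p'}$ and $p'$ is uniform and independent of $p$.

Fix $p,p'\in[\lambda,1-\lambda]$. We claim that the law of $x$ is within $\lambda$ of $\mu_{\rho p'+(1-\rho)p}$. Write $p=\lambda p'+(1-\lambda)\tilde p$, noting that $\tilde p\in[0,1]$. Enlarge $R$ to $R^+$ by adding each other coordinate with probability $\lambda$. We may generate $x$ using $\mu_{p'}$ on $R^+\setminus R$ and $\mu_{\tilde p}$ outside $R^+$. It is then enough to show that, given $R^+$, the law $\nu$ of $x$ on $R^+$ is within $\lambda$ of $\mu_{p'}$. So condition on $R^+$. Its elements now lie in $R$ independently, with probability at most $\rho/\lambda$.

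Take a real orthonormal basis $1,\chi_1,\chi_2$ for the functions of one coordinate under $\mu_{p'}$. These functions are bounded by $\sqrt{2/\lambda}$. Say that $S\subseteq R^+$ \emph{survives} if $S\subseteq R$ and no $t_j$ has support meeting $S$ in exactly one point. If $S$ does not survive, then given $R$ and the $t_j$, some coordinate of $x$ in $S$ has law $\mu_{p'}$ and is independent of the others in $S$. Every product $\prod_{i\in S}\chi_{k_i}(x_i)$ with $k_i\in\{1,2\}$ then has conditional mean zero. By Parseval's identity,
\begin{equation}\label{chi}
\E_{\mu_{p'}}\Big(\frac{d\nu}{d\mu_{p'}}-1\Big)^2\le\sum_{S\ne\emptyset}(4/\lambda)^{|S|}\,\PP(S\text{ survives})^2 .
\end{equation}

Consider a pool of size $k$. Call a subset of it \emph{paired} if no group meets it in exactly one point; in the final pool, which is not divided, all subsets count as paired. For $1\le d\le k$, the number of paired $d$-sets is at most $(6s)^d(k/d)^{d/2}$. This is clear for the final pool. For the others, put $\tau=\sqrt{d/k}/(4s)$. With $b$ running over the sizes of the groups, the number is at most
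\[
\tau^{-d}\prod_b\big((1+\tau)^b-b\tau\big)\le\tau^{-d}\exp\Big(\sum_bb^2\tau^2\Big)\le\tau^{-d}e^{d/4},
\]
which gives the bound. Dividing by $\binom kd\ge(k/d)^d$, we see that a given $d$-subset of the pool is paired with probability at most $(6s)^d(d/k)^{d/2}$.

For each $0\le j<L$, at most one pool has size in $[2^j,2^{j+1})$; call it $R_j$. If $S$ survives, assign each of its elements to the last pool containing it. This gives a partition $\mathbf S=(S_j)$ of $S$ in which each non-empty $S_j$ is a paired subset of $R_j$. For a fixed sequence $\mathbf S$ of disjoint sets, let $P(\mathbf S)$ be the probability of this last event. Fix the sizes $d_j=|S_j|$, with sum $d$. Revealing $R$ and then the rounds in order, we have
\[
P(\mathbf S)\le(6s\rho/\lambda)^d\prod_j(d_j/2^j)^{d_j/2},\qquad\sum_{\mathbf S}P(\mathbf S)\le(6s)^d\prod_j(2^{j+1}/d_j)^{d_j/2},
\]
where the products omit those $j$ with $d_j=0$. Hence $\sum_{\mathbf S}P(\mathbf S)^2\le(51s^2\rho/\lambda)^d$. There are at most $L^d$ choices for the sizes, and a $d$-set has $L^d$ partitions $\mathbf S$. So the Cauchy--Schwarz inequality gives
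\[
\sum_{|S|=d}\PP(S\text{ survives})^2\le(51s^2L^2\rho/\lambda)^d.
\]
The right side of (\ref{chi}) is therefore at most $\sum_{d\ge1}(\lambda^2/2)^d\le\lambda^2$, proving the claim.

Averaging over $p$ and $p'$, the law of $x$ is within $5\lambda+\rho$ of $\mu$. Finally, condition on $|R|\ge\rho N/2$. By Chebyshev's inequality this changes the law by at most $4/(\rho N)$, and it makes the dimension at least $(\rho N/2-2s)/(4s)$. If $C_2$ is large enough, the total error is at most $\eta$ and the dimension is at least $m$.
\end{proof}

\section{Doubling the density}

We can now put the pieces together. Reflection in a point of $\M$ takes the rest of $\M$ to a set disjoint from $\M$. The two sets stay almost disjoint after averaging over the level sets of the phases, and so one of them must be twice as dense as expected somewhere.

\begin{proof}[Proof of Lemma \ref{increment}]
Let $f=1_\M$, let $g$ attain $e_\alpha(\M)$, and apply Lemma \ref{chain} to $\varphi=(f-\alpha)g$. As $\mu(\G)\ge\gamma/2$, there is $q\in[\gamma/8,1-\gamma/8]$ with $\mu_q(\G)\ge\gamma/4$. Put $\eta=10^{-4}\gamma^3$ and $\epsilon=\eta^{C_1+1}$. By taking $C_0$ large, we may assume that $\epsilon n$ exceeds any fixed power of $1/\eta$.

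Split $[n]$ at random into $F,A,B,U$, each coordinate independently going into the first three parts with probabilities $q-\eta/2$, $\epsilon$ and $\eta$. Choose independently uniform sign vectors $v$ on $F$ and $b,b'$ on $B$, and points $a\in Q_A$ and $u\in Q_U$ with law $\mu$. Set
\[
x=(v,a,b,u),\qquad y=(v,-a,b',-u),\qquad z=\tfrac12(x+y)=\big(v,0,\tfrac12(b+b'),0\big).
\]
Then $x$ and $y$ have the same support, and $z$ has law $\mu_q$. Write $\E'$ for expectation conditional on $z\in\G$, and note that this conditioning does not involve $a$ or $u$.

Given $z$, each coordinate of $Z(z)$ lies outside $U$ independently with probability $\sigma=(\epsilon+\eta/2)/(1-q)\le8\eta/\gamma$. So the law of $x-z$ on $Q_{Z(z)}$ is a mixture of averages of $\mu_p$ over intervals of length $1-\sigma$, and is within $\sigma$ of $\mu$. The same holds for $y-z$. If $z\in\M$, then $f(x)f(y)=0$ unless $x=z$. Since $\varphi$ takes values in an interval of length $1$, the properties of $\G$ give
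\begin{equation}\label{two}
\E'(\varphi(x)+\varphi(y))\ge\gamma-2\sigma,\qquad\E'f(x)f(y)\le\frac2{\gamma n}+\sigma\le\frac{10\eta}\gamma .
\end{equation}

For each $F$ and $v$, apply Lemma \ref{phases} to $f(v,\cdot)$. This is allowed, as a coordinate outside $F$ lies in $B$ with probability between $\eta$ and $1/2$, and in $A$ with probability at most $8\epsilon/\gamma\le\eta^{C_1}$. Adding zero vectors if necessary, we obtain $r=\lfloor\eta^{-2}\rfloor$ vectors $\theta_l\in\mathbb R^A$. For each $l$, divide $\mathbb R/2\pi\mathbb Z$ into $\lceil2\pi/\eta\rceil$ equal arcs. By considering a random rotation we can arrange, when $A\neq\emptyset$, that
\begin{equation}\label{boundary}
\mu\{a:\text{some }\theta_l\cdot a\text{ is within }1/|A|\text{ of an end of its arc}\}\le\frac{3r}{\eta|A|}.
\end{equation}
Partition $Q_A$ into \emph{cells} according to the support of $a$ and the arcs containing the $\theta_l\cdot a$. The cells depend only on the split and on $v$.

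With everything except $a$ fixed, regard $f(x)$ and $f(y)$ as functions $f_1(a)$ and $f_2(a)$, and let $d_1,d_2$ be their averages on cells. If $a'$ is a uniform point in the cell of $a$, then
\[
\E_{a,u}(f_1f_2-d_1d_2)=\E_{a,a'}\big((M_a-M_{a'})w\big)(b),\qquad\text{where }w(u)=f(v,-a,b',-u).
\]
The function $w$ is bounded by $1$ and does not depend on $b$. So by Lemma \ref{phases} this quantity has expected absolute value at most $5\eta$. As $\PP(z\in\G)\ge\gamma/4$, it follows from (\ref{two}) that $\E'd_1d_2\le30\eta/\gamma$. Hence $\E'\min(d_1,d_2)\le\sqrt{30\eta/\gamma}\le0.06\gamma$.

Now $g(x)=g(y)$ is constant on cells, so (\ref{two}) also gives $\E'(d_1+d_2-2\alpha)g(x)\ge\gamma-2\sigma$. Writing $t_+=\max(t,0)$, we have
\[
(d_1+d_2-2\alpha)g(x)\le(d_1-2\alpha)_++(d_2-2\alpha)_++\min(d_1,d_2),
\]
and therefore
\[
\E'\big((d_1-2\alpha)_++(d_2-2\alpha)_+\big)\ge0.9\gamma .
\]
By Chebyshev's inequality, the splits with $|A|<\epsilon n/2$ contribute at most $32/(\gamma\epsilon n)\le0.1\gamma$ to this. So we can fix everything except $a$, and fix $i\in\{1,2\}$, in such a way that $N=|A|\ge\epsilon n/2$ and $\E_\mu(d_i-2\alpha)_+\ge0.4\gamma$. If $E$ is the union of the cells on which $d_i>2\alpha$, this says that
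\[
\E_\mu(f_i-2\alpha)1_E\ge0.4\gamma .
\]
Note that $f_i$ is the indicator function of the trace of $\M$ on a subspace of dimension $N$.

Take the random subspace $\Sigma$ of $Q_A$ given by Lemma \ref{tilt}. If $C_0$ is large enough, that lemma applies and $\Sigma$ has dimension at least $m$. For $a\in\Sigma$, let $g_\Sigma(a)=1$ if the support of $a$, together with the arcs of the base point of $\Sigma$, describes a cell of $E$, and let $g_\Sigma(a)=0$ otherwise. On $\Sigma$ this function depends only on the support. By Lemma \ref{tilt}(i), it agrees with $1_E$ outside the set in (\ref{boundary}), which has measure at most $\eta$. So Lemma \ref{tilt}(ii) gives, for a random point $a$ of $\Sigma$,
\[
\E\,(f_i(a)-2\alpha)g_\Sigma(a)\ge0.4\gamma-7\eta\ge\gamma/4 .
\]
Some value of $\Sigma$ is therefore a subspace of the required kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
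We may assume that $n$ is large and that $\delta=\mu(\M)>0$. Taking $g=1$ shows that $e_{\delta/2}(\M)\ge\delta/2$. Let $k=\lceil\log_2(2/\delta)\rceil$. If we could apply Lemma \ref{increment} $k$ times, we would obtain a set with positive excess over some $\alpha\ge1$, which is impossible. Throughout these applications $\gamma$ would be at least $4^{-k}\delta/2\ge\delta^3/32$. So we must have
\[
n\Big(\frac{\delta^3}{32\log n}\Big)^{C_0k}<3.
\]
Thus $\log n=O(k^2+k\log\log n)$, so $k=\Omega(\sqrt{\log n})$. This is the first bound.

For the second, let $A$ contain each coordinate independently with probability $n^{-3/4}$. Choose a point $x$ uniformly outside $A$ and according to $\mu$ on $A$. Except with probability $O(n^{-1/4})$ we have $|A|\ge n^{1/4}/2$. Applying the first bound with the coordinates outside $A$ fixed, we get $\PP(x\in\M)=O(e^{-c'\sqrt{\log n}})$ for an absolute $c'>0$. On the other hand, the law of $x$ is a mixture of measures $\mu_p$ with $|p-2/3|\le n^{-3/4}$. The density of such a $\mu_p$ with respect to the uniform measure has second moment $(1+\frac92(p-\frac23)^2)^n=1+O(n^{-1/2})$. Hence $x$ is within $O(n^{-1/4})$ of uniform, and the second bound follows.
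\end{proof}

The square root in Theorem \ref{main} arises because each of about $\log(1/\delta)$ steps costs a power of $\delta$ in the dimension. We expect that the levels are in fact best possible up to a constant factor, in the following strong form.

\begin{conjecture}
There is an absolute constant $C$ such that every Moser set $\M\subseteq Q_n$ satisfies $\sum_{k}|\M_k|/\big(2^k\binom nk\big)\le C$.
\end{conjecture}

\noindent This would give $|\M|=O(3^n/\sqrt n)$. A bound of $3^n/n^c$, for any fixed $c>0$, is already beyond the argument given here.

\begin{thebibliography}{99}
\bibitem{csp} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, On approximability of satisfiable $k$-CSPs: VI, preprint (2024).
\bibitem{bklm} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, Reasonable bounds for combinatorial lines of length three, arXiv:2411.15137.
\bibitem{bkm} A. Bhangale, S. Khot and D. Minzer, Effective bounds for restricted 3-arithmetic progressions in $\mathbb F_p^n$, \emph{Discrete Analysis} (2024).
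\bibitem{chvatal} V. Chv\'atal, Remarks on a problem of Moser, \emph{Canad. Math. Bull.} 15 (1972), 19--21.
\bibitem{fk} H. Furstenberg and Y. Katznelson, A density version of the Hales--Jewett theorem, \emph{J. Anal. Math.} 57 (1991), 64--119.
\bibitem{gl} J. R. Griggs and W.-T. Li, The partition method for poset-free families, \emph{J. Comb. Optim.} 25 (2013), 587--596.
\bibitem{hm} A. W. Harrow and A. Montanaro, Testing product states, quantum Merlin--Arthur games and tensor optimization, \emph{J. ACM} 60 (2013), Article 3.
\bibitem{hb} D. R. Heath-Brown, Integer sets containing no arithmetic progressions, \emph{J. London Math. Soc.} 35 (1987), 385--394.
\bibitem{katona} G. O. H. Katona, A simple proof of the Erd\H{o}s--Chao Ko--Rado theorem, \emph{J. Combin. Theory Ser. B} 13 (1972), 183--184.
\bibitem{komlos} J. Koml\'os, Solution to problem P.170 by Leo Moser, \emph{Canad. Math. Bull.} 15 (1972), 312--313.
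\bibitem{ll} I. Leader and E. Long, Tilted Sperner families, \emph{Discrete Appl. Math.} 163 (2014), 194--198.
\bibitem{moser} L. Moser, Problem P.170, \emph{Canad. Math. Bull.} 13 (1970), 268.
\bibitem{polymoser} D. H. J. Polymath, Density Hales--Jewett and Moser numbers, in \emph{An Irregular Mind}, Bolyai Soc. Math. Stud. 21 (2010), 689--753.
\bibitem{polydhj} D. H. J. Polymath, A new proof of the density Hales--Jewett theorem, \emph{Ann. of Math.} 175 (2012), 1283--1327.
\bibitem{sz} E. Szemer\'edi, Integer sets containing no arithmetic progressions, \emph{Acta Math. Hungar.} 56 (1990), 155--158.
\end{thebibliography}

\end{document}
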